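\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\ha}{\hat\alpha}
\newcommand{\hb}{\hat\beta}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}
\numberwithin{equation}{section}

\title[Isolated singularities of the Lane--Emden system]{Isolated singularities of the Lane--Emden system on and below the critical hyperbola}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the positive solutions of the Lane--Emden system $-\Delta u=v^p$, $-\Delta v=u^q$ near an isolated singularity, in every dimension $n\geq3$. On the whole critical hyperbola, the singularity is removable or the solution converges to a Fowler-type solution at a power rate. Below the hyperbola, whenever a homogeneous solution exists, the singularity is removable or the solution converges to the homogeneous one at a power rate. No symmetry, growth or integrability condition is assumed. This extends the theorems of Gidas--Spruck, Caffarelli--Gidas--Spruck and Korevaar--Mazzeo--Pacard--Schoen to a system that is not conformally invariant.
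\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq3$ and $p,q>0$ with $pq>1$. We study positive classical solutions of the Lane--Emden system
\begin{equation}\label{S}
-\Delta u=v^p,\qquad -\Delta v=u^q
\end{equation}
in the punctured ball $\Omega=B_1\setminus\{0\}\subset\R^n$. The system is invariant under the dilations $(u,v)\mapsto(\lambda^\alpha u(\lambda\,\cdot),\lambda^\beta v(\lambda\,\cdot))$, where
\[
\alpha=\frac{2(p+1)}{pq-1},\qquad \beta=\frac{2(q+1)}{pq-1},\qquad\text{so that}\quad p\beta=\alpha+2,\quad q\alpha=\beta+2 .
\]
The origin is a \emph{removable} singularity if $(u,v)$ extends to a classical solution in $B_1$. Otherwise we call the solution \emph{singular}.

We use two hypotheses on the exponents.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} The numbers $\ha:=n-2-\alpha$ and $\hb:=n-2-\beta$ are positive.
\item\label{H2} $\gamma:=\alpha+\beta-(n-2)\geq0$, or equivalently $\frac1{p+1}+\frac1{q+1}\geq\frac{n-2}{n}$.
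\end{enumerate}
The equality $\gamma=0$ defines the \emph{critical hyperbola}, on which \ref{H1} is automatic. The case $\gamma>0$ is \emph{subcritical}. Hypothesis \ref{H1} says that there is a \emph{homogeneous solution} $(U_*|x|^{-\alpha},V_*|x|^{-\beta})$, where the positive constants $U_*,V_*$ are determined by $\alpha\ha U_*=V_*^p$ and $\beta\hb V_*=U_*^q$.

Rescaling at the origin leads to the limit system
\begin{equation}\label{LS}
-\Delta u=v^p,\qquad -\Delta v=u^q\qquad\text{in }\R^n\setminus\{0\}.
\end{equation}
A \emph{Fowler-type solution} is a positive radial solution of \eqref{LS} for which the pair $(|x|^\alpha u,|x|^\beta v)$ is a periodic, possibly constant, function of $\log|x|$. The natural bounds are
\begin{align}
u(x)\leq C|x|^{-\alpha},&\qquad v(x)\leq C|x|^{-\beta},\label{up}\\
u(x)\geq c|x|^{-\alpha},&\qquad v(x)\geq c|x|^{-\beta}.\label{low}
\end{align}
Our first two theorems concern the limit system.

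\begin{theorem}[Radial Symmetry]\label{RS}
Assume \ref{H1} and $\gamma>-1$. Every positive unbounded solution of \eqref{LS} that satisfies \eqref{up} is radial.
\end{theorem}

\begin{theorem}[Classification]\label{class}
Assume \ref{H1} and \ref{H2}. Every solution of \eqref{LS} that satisfies \eqref{up} and \eqref{low} is a Fowler-type solution. If $\gamma>0$, it is the homogeneous solution.
\end{theorem}

They supply the models for the local problem.

\begin{theorem}[Main Result]\label{main}
Assume \ref{H1} and \ref{H2}, and let $(u,v)$ be a positive singular solution of \eqref{S} in $\Omega$. Then there are $\kappa>0$ and a Fowler-type solution $(u_0,v_0)$ such that
\[
u(x)=\big(1+O(|x|^\kappa)\big)u_0(x),\qquad v(x)=\big(1+O(|x|^\kappa)\big)v_0(x)\qquad\text{as }x\to0 .
\]
If $\gamma>0$, then $(u_0,v_0)$ is the homogeneous solution.
\end{theorem}

For $p=q$ and $u=v$, our hypotheses read $\frac n{n-2}<p\leq\frac{n+2}{n-2}$. The asymptotics are then due to Gidas and Spruck \cite{GS} for subcritical $p$, and to Caffarelli, Gidas and Spruck \cite{CGS} for critical $p$. Korevaar, Mazzeo, Pacard and Schoen \cite{KMPS} obtained the power rate in the critical case. For $p=1$ the system is a biharmonic equation, which was treated by Frank and K\"onig \cite{FK}, Yang \cite{Y}, and Jin and Xiong \cite{JX}. Caju, do \'O and Silva Santos \cite{CDS} proved Fowler asymptotics for a critical system of Gross--Pitaevskii type on a curved background. Chen, Yang and Yu \cite{CYY} studied another conformally invariant system in the punctured ball. The Kelvin transform, on which most of these arguments rely, does not preserve \eqref{S} unless $p=q=\frac{n+2}{n-2}$.

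For \eqref{S} itself, Bidaut-V\'eron \cite{BV} studied the range $\max\{\alpha,\beta\}>n-2$, and Bidaut-V\'eron and Giacomini \cite{BVG} studied radial solutions. Pol\'a\v cik, Quittner and Souplet \cite{PQS} showed that a Liouville theorem implies the bound \eqref{up}. The entire solutions have only recently been classified, and we use that classification in the following form.

\begin{theoremA}
\begin{enumerate}[label=\rm(\roman*)]
\item {\rm(OpenAI \cite{OAI})} If $\gamma>0$, then \eqref{S} has no positive classical solution in $\R^n$.
\item {\rm(Guo, Hu, Peng and Yuan \cite{GHPY})} If $\gamma=0$, every positive classical solution of \eqref{S} in $\R^n$ is obtained by translation and dilation from the radial ground state $(\su,\sv)$ with $\su(0)=1$.
\item {\rm(Hulshof and van der Vorst \cite{HV})} Let $\gamma=0$ and $p\leq q$. As $r\to\infty$, $\sv(r)$ is asymptotic to a positive multiple of $r^{2-n}$. The function $\su(r)$ is asymptotic to a positive multiple of $r^{2-n}$, $r^{2-n}\log r$ or $r^{2-p(n-2)}$, according as $p$ is larger than, equal to or smaller than $\frac n{n-2}$.
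\end{enumerate}
\end{theoremA}

The work closest to ours is that of Huang, Jiang, Zhou and Zhou \cite{HJZZ}. They classified the singular solutions of the limit system \eqref{LS} on the critical hyperbola, without growth assumptions. The case $\gamma=0$ of Theorems \ref{RS} and \ref{class} is therefore theirs. We prove both cases because we need the subcritical one, as well as information on Jacobi fields. A Hartree analogue is considered in \cite{HLE}. To our knowledge the local problem in $\Omega$, which Theorem \ref{main} settles, was open for general exponents both on and below the hyperbola.

Our plan is the one that \cite{CDS} carries out for a system, following \cite{KMPS}. An upper bound gives a Harnack inequality. A Pohozaev invariant excludes thin necks. A Wronskian rigidifies the coupled ODE, and a rescaling argument of Leon Simon turns a description of the Jacobi fields into a rate. In \cite{CDS} the Wronskian of the two components vanishes, and the system reduces to a single equation. Here there is no such reduction, and we use the Wronskian of two Jacobi fields instead. The first step for local solutions is the following estimate.

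\begin{theorem}\label{upper}
Assume \ref{H1} and \ref{H2}. Every positive solution of \eqref{S} in $\Omega$ satisfies \eqref{up} for $0<|x|<1/2$.
\end{theorem}

For $\gamma>0$ this is the argument of \cite{PQS} combined with Theorem A(i). For $\gamma=0$ we must exclude ground states that concentrate near the singularity. In place of moving spheres we slide the dilations of the ground state underneath the solution, and then apply a one-sided Liouville theorem to the linearized system.

When $\gamma=0$, a solution has a Pohozaev invariant $P(u,v)$, defined in \eqref{P} below. It detects the singularity.

\begin{theorem}\label{lower}
Assume \ref{H1} and \ref{H2}. Every positive singular solution of \eqref{S} in $\Omega$ satisfies \eqref{low} for $0<|x|<1/2$. If $\gamma=0$, every positive solution has $P(u,v)\leq0$, with equality exactly when the origin is removable.
\end{theorem}

\begin{remark}
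Theorem A is used only in Section \ref{pb}. We make no claim about local solutions above the critical hyperbola, or about the borderline $\max\{\alpha,\beta\}=n-2$.
\end{remark}

Section \ref{cl} contains the proofs of Theorems \ref{RS} and \ref{class} and the analysis of Jacobi fields. Theorems \ref{upper} and \ref{lower} are proved in Section \ref{pb}, and Theorem \ref{main} in Section \ref{conv}. Hypothesis \ref{H1} is in force throughout, and so is \ref{H2} from Subsection \ref{ode} on.

\section{Classification for the limit system}\label{cl}

\subsection{Radial symmetry}

We use an infinitesimal form of continuous Steiner symmetrization \cite{Br}, as applied to interaction energies by Carrillo, Hittmeir, Volzone and Yao \cite{CHVY}. Comparisons between intervals in the level sets of the source terms also underlie \cite{OAI}.

\begin{proof}[Proof of Theorem \ref{RS}]
Let $K$ be the fundamental solution of $-\Delta$, and put $f=v^p$, $g=u^q$. Then $f\leq C|x|^{-\alpha-2}$ and $g\leq C|x|^{-\beta-2}$. The function $u-K*f$ is harmonic off the origin and is $O(|x|^{-\alpha})$, so it vanishes by \ref{H1}. Likewise $v=K*g$. Moreover
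\begin{equation}\label{grad}
|\nabla K|*f\leq C|x|^{-\alpha-1},\qquad |\nabla K|*g\leq C|x|^{-\beta-1}.
\end{equation}
Since the hypotheses are rotation invariant, it suffices to show that $f$ and $g$ are even in $x_n$.

For $z\in\R^{n-1}\setminus\{0\}$ and $s>0$, the part of the line $\{z\}\times\R$ where $f>s$ is a countable union of disjoint bounded open segments. Let $\mathcal I$ be the set of all these segments, each labelled by its level $s$. Give $\mathcal I$ the measure $dz\,ds$ times counting measure. The endpoints of the segment of level $s$ through $x$ are semicontinuous in $(x,s)$, so all the sets below are measurable. The layer cake formula reads
\[
\int_{\mathcal I}\Big(\int_Ih\,dx_n\Big)dI=\int_{\R^n}fh\,dx .
\]
Define $\mathcal J$ from $g$ in the same way. Let $c_I$ be the last coordinate of the midpoint of $I$, and set
\[
F(I,J)=\int_I\int_J\partial_nK(x-y)\,dy_n\,dx_n .
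\]

Suppose that $I$ and $J$ lie on different lines, and put $d=c_I-c_J$. Then
\[
F(I,J)=\int_0^\infty k'(\tau)\,\big(m(\tau-d)-m(\tau+d)\big)\,d\tau .
\]
Here $k$ is the restriction of $K$ to a vertical line missing the origin, so $k'(\tau)<0$ for $\tau>0$. The function $m$ is the convolution of the indicator functions of two centered intervals, so it is even, compactly supported and nonincreasing in $|\tau|$. Hence $F(I,J)<0$ if $c_I>c_J$, and $F(I,J)>0$ if $c_I<c_J$.

The function $v$ has the same value at the two ends of $I$, and $u$ has the same value at the two ends of $J$. Therefore
\begin{equation}\label{force}
\int_{\mathcal J}F(I,J)\,dJ=\int_I\partial_nv=0,\qquad \int_{\mathcal I}F(I,J)\,dI=-\int_J\partial_nu=0 .
\end{equation}
Fix $\lambda>0$. Let $\mathcal I_+=\{c_I>\lambda\}$ and $\mathcal I_-=\mathcal I\setminus\mathcal I_+$, and define $\mathcal J_\pm$ similarly. A segment in $\mathcal I_+$ has level less than $M=\sup_{x_n>\lambda}f<\infty$. Thus
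\[
\iint_{\mathcal I_+\times\mathcal J}|F|\leq\int_{\R^n}\min\{f,M\}\,(|\nabla K|*g)\,dx<\infty ,
\]
by \eqref{grad}, because $\beta+1<n$ and $\alpha+\beta+3=n+1+\gamma>n$. In the same way $F$ is integrable on $\mathcal I\times\mathcal J_+$. Both integrals of $F$ vanish by \eqref{force}. Subtracting them gives
\[
\iint_{\mathcal I_+\times\mathcal J_-}F=\iint_{\mathcal I_-\times\mathcal J_+}F .
\]
Almost everywhere, the integrand is negative on the left and positive on the right. So both product sets are null.

One of $f,g$ is unbounded, say $f$. The segments of level greater than $M$ then form a subset of $\mathcal I_-$ of positive measure. Hence $\mathcal J_+$ is null. It follows that $\mathcal J_-$ is not null, and so $\mathcal I_+$ is null. Letting $\lambda\to0$ and then reversing the $x_n$-axis, we find $c_I=c_J=0$ for almost all $I$ and $J$. Thus $f$ and $g$ are even in $x_n$.
\end{proof}

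\subsection{ODE analysis}\label{ode}

Write $x=e^{-t}\theta$ with $\theta\in\Sp$, and put $U=|x|^\alpha u$, $V=|x|^\beta v$. The system becomes
\begin{equation}\label{cyl}
\mathcal L_1U-\Delta_\theta U=V^p,\qquad \mathcal L_2V-\Delta_\theta V=U^q,
\end{equation}
where $\mathcal L_1=(\alpha+\partial_t)(\ha-\partial_t)$ and $\mathcal L_2=(\beta+\partial_t)(\hb-\partial_t)$. Note that $\ha=\beta-\gamma$ and $\hb=\alpha-\gamma$. Dots denote derivatives in $t$. For a radial solution, the vector
\[
X=(U,\ \alpha U+\dot U,\ -V,\ -\beta V-\dot V)
\]
solves the system $\dot X=\mathcal F(X)$ given by
\begin{equation}\label{ODE}
\begin{aligned}
\dot X_1&=-\alpha X_1+X_2,&\qquad \dot X_2&=\ha X_2-(-X_3)^p,\\
\dot X_3&=-\beta X_3+X_4,&\qquad \dot X_4&=\hb X_4+X_1^q
\end{aligned}
\end{equation}
in the phase space $\{X_1>0>X_3\}$. Its only equilibrium $X_*$ corresponds to $(U_*,V_*)$. We call a solution \emph{pinched} if it is defined on $\R$ and $U,V$ lie between two positive constants. Gradient estimates show that $X$ is then bounded.

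The derivative of a solution, and the difference of two solutions, satisfy a linear system
\begin{equation}\label{lin}
\dot y_1=-\alpha y_1+y_2,\quad \dot y_2=\ha y_2+ay_3,\quad \dot y_3=-\beta y_3+y_4,\quad \dot y_4=\hb y_4+by_1,
\end{equation}
with positive continuous coefficients $a(t),b(t)$. We introduce the Wronskian and the energy
\begin{gather*}
W(y,z)=y_2z_3-y_3z_2+y_4z_1-y_1z_4,\\
E(X)=\dot U\dot V-\alpha\beta UV+\frac{V^{p+1}}{p+1}+\frac{U^{q+1}}{q+1}.
\end{gather*}
Since $\dot U\dot V-\alpha\beta UV=\alpha X_1X_4+\beta X_2X_3-X_2X_4$, differentiation gives
\begin{equation}\label{dE}
dE_X(y)=W(\mathcal F(X),y)+\gamma\,(X_2y_3+X_4y_1).
\end{equation}
In particular $E$ is conserved when $\gamma=0$.

Let $\mathcal C=\{y\in\R^4:\ y_1y_3<0\text{ or }y_2y_4<0\}$. A vector of $\mathcal C$ cannot have two cyclically consecutive zero entries. We call a solution of \eqref{lin} on $\R$ \emph{central} if it vanishes identically or stays in $\mathcal C$. Parts (i) and (ii) of the next lemma are sign arguments of the kind used in \cite{MPS,vdB,FK}. An analogue of (iii) appears in \cite{JLX} for the boundary Yamabe equation.

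\begin{lemma}\label{cone}
\begin{enumerate}[label=\rm(\roman*)]
\item A solution of \eqref{lin} with $|y(t)|\leq C(1+|t|)$ is central.
\item If a solution of \eqref{lin} is a pointwise limit of central solutions of systems of the same form, then it is central.
\item If $y,z$ are linearly independent solutions of \eqref{lin} and all their linear combinations are central, then $W(y,z)$ never vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement of $\mathcal C$ is the union of the closed orthants $\pm Q_+$ and $\pm Q_-$, where
\[
Q_+=\{y_1,y_2,y_3,y_4\geq0\},\qquad Q_-=\{y_1,y_3\geq0\geq y_2,y_4\}.
\]
The system \eqref{lin} is cooperative and irreducible. So a nontrivial solution that meets $Q_+$ lies in the interior of $Q_+$ at all later times. There $\dot y_2\geq\ha y_2>0$, and the solution grows exponentially. The vector $(y_1,-y_2,y_3,-y_4)(-t)$ also solves a cooperative irreducible system. So a nontrivial solution that meets $Q_-$ lies in the interior of $Q_-$ at all earlier times. There $\dot y_1\leq-\alpha y_1<0$, and the solution grows exponentially as $t\to-\infty$. This proves (i) and (ii).

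In (iii), fix a time. The values of the linear combinations fill a plane on which $(y_2,y_3)$ are coordinates. After a change of basis, $(y_2,y_3)=(1,0)$ and $(z_2,z_3)=(0,1)$. Since $y\in\mathcal C$, we have $y_4<0$. The vector $w=z_4y-y_4z$ has $w_4=0$ and $w_3>0$, so $w_1<0$. Finally $W(y,z)=1-w_1>0$.
\end{proof}

By (i), the derivative of a pinched solution and the difference of two pinched solutions are central. We next linearize at the equilibrium. Let $A=D\mathcal F(X_*)$.

\begin{lemma}\label{eq}
If $\gamma>0$, then $X_*$ is hyperbolic, and its unstable subspace is spanned by a vector in the interior of $Q_+$. If $\gamma=0$, then $dE(X_*)=0$, and $D^2E(X_*)(y,y)\neq0$ for every nontrivial central solution of $\dot y=Ay$.
\end{lemma}

\begin{proof}
The eigenvalues of $A$ are the roots of
\[
(\zeta+\alpha)(\zeta-\ha)(\zeta+\beta)(\zeta-\hb)=pq\,\alpha\ha\beta\hb .
\]
This equation is invariant under $\zeta\mapsto-\gamma-\zeta$. It has a real root $\zeta_+>\max\{\ha,\hb\}$, and hence the root $\zeta_-=-\gamma-\zeta_+<-\max\{\alpha,\beta\}$. Solving \eqref{lin} row by row shows that $\zeta_\pm$ has an eigenvector in the interior of $Q_\pm$. The four roots have sum $-2\gamma$ and product $(1-pq)\alpha\ha\beta\hb<0$. So the other two roots have sum $-\gamma$ and positive product. This proves the first assertion.

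If $\gamma=0$, those two roots are purely imaginary and nonzero. A central solution $y$ has no component along the eigenvectors of $\ze_\pm$, since such a component would dominate as $t\to\pm\infty$. Hence $y$ and $Ay$ are bounded and linearly independent. By \eqref{dE} and Lemma \ref{cone}, $dE(X_*)=0$ and $D^2E(X_*)(y,y)=W(Ay,y)\neq0$.
\end{proof}

\subsection{Proof of the classification}

In the critical case the Wronskian shows that the energy separates nearby orbits.

\begin{proposition}\label{rigid}
Let $\gamma=0$. Let $\Gamma$ be a nonempty compact connected invariant subset of the phase space on which $E$ is constant. Then $\Gamma$ is either $\{X_*\}$ or a periodic orbit.
\end{proposition}

\begin{proof}
If $X_*\in\Gamma$, it is isolated in $\Gamma$. Otherwise take solutions $X^k$ in $\Gamma$ with $0<h_k=|X^k(0)-X_*|\to0$. A subsequence of $(X^k-X_*)/h_k$ converges to a nontrivial solution of $\dot y=Ay$, which is central by Lemma \ref{cone}. Since $E(X^k)=E(X_*)$, we get $D^2E(X_*)(y,y)=0$, contrary to Lemma \ref{eq}.

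Now let $X$ be a nonconstant solution in $\Gamma$. We claim that near $X(0)$ the set $\Gamma$ is a short arc of this orbit. Otherwise, after small shifts in time, there are solutions $X^k$ in $\Gamma$ with
\[
0<h_k=|X^k(0)-X(0)|\to0,\qquad X^k(0)-X(0)\perp\dot X(0).
\]
A subsequence of $(X^k-X)/h_k$ converges to a solution $y$ of the linearized system along $X$, and $y$ is independent of $\dot X$. For each $c\in\R$,
\[
y+c\dot X=\lim_{k\to\infty}h_k^{-1}\big(X^k-X(\cdot-ch_k)\big)
\]
is central, and so is $\dot X$. Hence $W(\dot X,y)\neq0$. But $E(X^k)=E(X)$ gives $dE_X(y)=0$, which contradicts \eqref{dE}.

Thus every orbit is open in $\Gamma$. By connectedness $\Gamma$ is a single orbit. If it is not $\{X_*\}$, it is a compact one-dimensional manifold, hence periodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
By Theorem \ref{RS} the solution is radial, so it gives a pinched solution $X$. If $\gamma=0$, apply Proposition \ref{rigid} to the closure of its orbit. Now let $\gamma>0$, and suppose that $X$ is not constant.

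\medskip
\noindent\textbf{Claim 1:} $X_*$ is not a limit point of $X(t)$ as $t\to-\infty$.

Suppose that $X(s_k)\to X_*$ with $s_k\to-\infty$. Fix a small $\varepsilon<|X(0)-X_*|$, and let $\tau_k$ be the first time after $s_k$ at which $|X-X_*|=\varepsilon$. Then $\tau_k-s_k\to\infty$. A limit $\tilde X$ of the translates $X(\tau_k+\cdot)$ is pinched and nonconstant, and it stays within $\varepsilon$ of $X_*$ for $t\leq0$. It therefore lies on the unstable manifold of $X_*$. By Lemma \ref{eq}, $\tilde X(t)-X_*\in\pm Q_+$ for very negative $t$. This is impossible, because $\tilde X-X_*$ is central.

\medskip
\noindent\textbf{Claim 2:} There is a nonconstant periodic solution.

We may assume that $X$ is not periodic. The function $\dot U$ cannot be free of zeros on arbitrarily long intervals of $(-\infty,0]$. Otherwise a limit of translates would have monotone $U$, and a further limit would have constant $U$. That limit would be $X_*$, contrary to Claim 1. The zeros of $\dot U$ are simple, since $\dot X$ is central. So the negative ones form a sequence $t_1>t_2>\cdots$ with bounded gaps, at which $U$ has alternately maxima and minima. Put $m_j=U(t_j)$.

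The plane curve $(U,\dot U)$ has no self-intersection, because $X(\cdot+s)-X$ is central and nontrivial for $s\neq0$. Its $j$th arc, $t_{j+1}\leq t\leq t_j$, is a graph over the interval $S_j$ with endpoints $m_j$ and $m_{j+1}$. These arcs lie alternately above and below the horizontal axis. One of the intervals $S_j,S_{j+1}$ strictly contains the other. If $S_{j+1}\subset S_j$, then arc $j+2$ starts inside $S_j$ and cannot cross arc $j$, so $S_{j+2}\subset S_{j+1}$. Thus the sequence $S_j$ is eventually monotone, and $m_{2j}\to m$, $m_{2j+1}\to m'$. By Claim 1, $m\neq m'$.

Along a subsequence, $X(t_{2j}+\cdot)$ tends to a nonconstant pinched solution $\tilde X$, and $t_{2j}-t_{2j+2}\to T>0$. The first two entries of the central solution $\tilde X-\tilde X(\cdot-T)$ vanish at $t=0$. Hence $\tilde X$ has period $T$.

\medskip
To finish, let $X$ be nonconstant and periodic, and follow it for one minimal period. Centrality of $\dot X$ and of the differences of translates shows that $(X_2,X_3)$ and $(X_4,X_1)$ are regular Jordan curves. At a maximum of $X_2$ we have $0\geq\ddot X_2=pV^{p-1}\dot X_3$ and $\dot X_3\neq0$. So the first curve runs clockwise. At a maximum of $X_4$ we have $0\geq\ddot X_4=qU^{q-1}\dot X_1$, so the second one does too. By \eqref{dE},
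\[
0=\oint dE=\gamma\oint(X_2\,dX_3+X_4\,dX_1).
\]
The last integral is minus the sum of the two enclosed areas. This is a contradiction.
\end{proof}

\subsection{Jacobi fields}

Fix a Fowler-type solution, and put $a=pV^{p-1}$ and $b=qU^{q-1}$. A \emph{Jacobi field} is a solution on $\R\times\Sp$ of
\begin{equation}\label{jac}
\mathcal L_1\Phi-\Delta_\theta\Phi=a\Psi,\qquad \mathcal L_2\Psi-\Delta_\theta\Psi=b\Phi .
\end{equation}
The radial ones are the solutions of \eqref{lin}. For spherical harmonics of degree one, translations give a growing Jacobi field. In the conformally invariant case a decaying one comes from the Kelvin transform. Here we obtain it by duality.

\begin{proposition}\label{jf}
A bounded Jacobi field whose components have zero mean on every sphere $\{t\}\times\Sp$ vanishes identically.
\end{proposition}

\begin{proof}
We have $\mathcal L_1+n-1=(\alpha+1+\partial_t)(\ha+1-\partial_t)$. The Green kernel of this operator is
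\[
k_1(t)=\tfrac1n e^{-(\alpha+1)t}\quad(t\geq0),\qquad k_1(t)=\tfrac1n e^{(\ha+1)t}\quad(t\leq0).
\]
Define $k_2$ in the same way from $\beta$ and $\hb$. Then
\begin{equation}\label{dual}
k_1(t)=e^{-\gamma t}k_2(-t).
\end{equation}
Put $\mathcal Th=k_1*\big(a\,k_2*(bh)\big)$. Let $(\phi,\psi)$ be the coefficients of the Jacobi field on a spherical harmonic of degree $\ell\geq1$. The Green kernels of $\mathcal L_i+\ell(\ell+n-2)$ are positive and at most $k_i$. Hence $|\phi|\leq\mathcal T|\phi|$.

Let $\mathcal T_\sigma=e^{-\sigma t}\,\mathcal T\,e^{\sigma t}$ for $\sigma\in\{1,-1-\gamma\}$. We let it act on continuous functions that have the same period as the solution; any period will do in the constant case. The functions $e^{-\sigma t}k_i$ are integrable by \ref{H1}. So $\mathcal T_\sigma$ is an integral operator on a circle, with a positive continuous kernel. By \eqref{dual}, the transpose of $\mathcal T_1$ is $b\,\mathcal T_{-1-\gamma}\,b^{-1}$.

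The periodic functions $X_2$ and $-X_4$ are positive, because $(\ha-\partial_t)X_2=V^p$ and $(\hb-\partial_t)(-X_4)=U^q$. Using $\alpha+2=p\beta$ we find
\[
(\mathcal L_1+n-1)(e^tX_2)=e^t(p\beta+\partial_t)V^p=a\,e^t(-X_4),
\]
and similarly $(\mathcal L_2+n-1)(-e^tX_4)=b\,e^tX_2$. Thus $\mathcal T_1X_2=X_2$. By the Krein--Rutman theorem, $\mathcal T_1$ has spectral radius one. The same then holds for $\mathcal T_{-1-\gamma}$, which therefore fixes a positive periodic function $h$.

The function $H=e^tX_2+e^{-(1+\gamma)t}h$ satisfies $\mathcal TH=H$ and tends to infinity as $|t|\to\infty$. If $\phi\not\equiv0$, then $|\phi|/H$ attains a maximum $\varepsilon>0$. At a maximum point,
\[
0=\varepsilon H-|\phi|\geq\mathcal T(\varepsilon H-|\phi|)>0,
\]
which is absurd. So $\phi=0$, and then $\psi=0$.
\end{proof}

\section{The Lane--Emden system in the punctured ball}\label{pb}

\subsection{The upper bound and the Harnack inequality}

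Suppose first that $\gamma=0$, and consider the ground state $(\su,\sv)$. Insert Theorem A(iii) into $-r^{n-1}\su'=\int_0^rs^{n-1}\sv^p\,ds$ and into the analogous formula for $\sv$. For $p\leq q$ this gives
\[
-\frac{r\su'}{\su}\to\min\{n-2,\ p(n-2)-2\}>\alpha,\qquad -\frac{r\sv'}{\sv}\to n-2>\beta
\]
as $r\to\infty$. Put $Z_1=r\su'+\alpha\su$ and $Z_2=r\sv'+\beta\sv$. Whatever the order of $p$ and $q$, there is therefore $L>0$ such that
\begin{equation}\label{Z}
\begin{gathered}
-C\su\leq Z_1<0\quad\text{and}\quad -C\sv\leq Z_2<0\qquad\text{for }r\geq L,\\
r^\alpha\su\to0\quad\text{and}\quad r^\beta\sv\to0\qquad\text{as }r\to\infty .
\end{gathered}
\end{equation}
The next lemma is a one-sided version of the nondegeneracy theorem of Frank, Kim and Pistoia \cite{FKP}.

\begin{lemma}\label{onesided}
Let $\gamma=0$, $a=p\sv^{p-1}$ and $b=q\su^{q-1}$. Suppose that
\[
-\Delta\phi=a\psi,\qquad-\Delta\psi=b\phi\quad\text{in }\R^n,\qquad \phi(0)=0,\quad\nabla\phi(0)=0 .
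\]
If $\phi\geq C_0Z_1$ and $\psi\geq C_0Z_2$ outside $B_L$ for some $C_0>0$, then $\phi=\psi=0$.
\end{lemma}

\begin{proof}
The spherical means $\bar\phi,\bar\psi$ solve the same system. Suppose that $\bar\psi(0)>0$. As long as $\bar\psi>0$, the function $\bar\phi$ is negative and decreasing, and so $\bar\psi$ is increasing. Hence $\bar\phi$ is negative and decreasing for all $r>0$. This contradicts $\bar\phi\geq C_0Z_1\to0$. If $\bar\psi(0)<0$, the same argument gives $\bar\psi\leq\bar\psi(0)$ everywhere, again a contradiction. Thus $\bar\psi(0)=0$, and both means vanish identically. The lower bounds now give
\begin{equation}\label{L1}
\fint_{\partial B_r}|\phi|\leq C\su(r),\qquad\fint_{\partial B_r}|\psi|\leq C\sv(r).
\end{equation}

Let $\phi_\ell(r),\psi_\ell(r)$ be the coefficients on a spherical harmonic of degree $\ell\geq1$. By \eqref{L1}, we have $\phi_\ell=G_\ell(a\psi_\ell)$ and $\psi_\ell=G_\ell(b\phi_\ell)$, where
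\[
G_\ell h(r)=\frac1{2\ell+n-2}\int_0^\infty\frac{\min\{r,s\}^\ell}{\max\{r,s\}^{\ell+n-2}}\,h(s)\,s^{n-1}\,ds .
\]
These kernels are symmetric and strictly decreasing in $\ell$. The positive functions $\xi=-\su'$ and $\eta=-\sv'$ satisfy $\xi=G_1(a\eta)$ and $\eta=G_1(b\xi)$. With respect to the measure $r^{n-1}dr$,
\[
\int b\xi|\phi_\ell|\leq\int b\xi\,G_1(a|\psi_\ell|)=\int a\eta|\psi_\ell|\leq\int a\eta\,G_1(b|\phi_\ell|)=\int b\xi|\phi_\ell| .
\]
The integrals are finite, since $b\xi|\phi_\ell|\leq C\su^{q+1}/r\leq Cr^{-n-1}$ for large $r$. So equality holds throughout. For $\ell\geq2$ this forces $\psi_\ell=0$. For $\ell=1$ it forces $\psi_1$ to have one sign, and then
\[
0=\phi_1'(0)=\frac1n\int_0^\infty a\psi_1\,ds
\]
gives $\psi_1=0$. Hence $\psi=0$ and $\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $M=u^{1/\alpha}+v^{1/\beta}$, and suppose that $|z_k|M(z_k)\to\infty$ with $z_k\to0$. Let $x_k$ maximize $(|z_k|/2-|x-z_k|)M(x)$ over the ball $|x-z_k|\leq|z_k|/2$. Put $d_k=|z_k|/2-|x_k-z_k|$ and $\varepsilon_k=1/M(x_k)$. Then $d_k/\varepsilon_k\to\infty$, and $M\leq2M(x_k)$ in $B_{d_k/2}(x_k)$. Hence a subsequence of
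\[
u_k(y)=\varepsilon_k^\alpha u(x_k+\varepsilon_ky),\qquad v_k(y)=\varepsilon_k^\beta v(x_k+\varepsilon_ky)
\]
converges in $C^2_{\rm loc}(\R^n)$ to a nontrivial nonnegative entire solution. Both of its components are positive, by the strong maximum principle. If $\gamma>0$, this contradicts Theorem A(i).

Let $\gamma=0$. The function $\su$ has a nondegenerate maximum at the origin. By Theorem A(ii) we may therefore move $x_k$ by $O(\varepsilon_k)$, and replace $\varepsilon_k$ by a comparable number, so that
\[
(u_k,v_k)\to(\su,\sv)\ \text{ in }C^2_{\rm loc}(\R^n),\qquad u_k(0)=1,\qquad\nabla u_k(0)=0 .
\]
Let $R_k=1/(4\varepsilon_k)$. The pair $(u_k,v_k)$ solves \eqref{S} in $\overline B_{R_k}$, except at one interior point that tends to infinity. Recall that a superharmonic function which is bounded below extends superharmonically across a point. In particular $u,v\geq c>0$ in $B_{1/2}\setminus\{0\}$. So $u_k\geq cR_k^{-\alpha}$ and $v_k\geq cR_k^{-\beta}$ in $\overline B_{R_k}$, and \eqref{Z} gives
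\begin{equation}\label{outer}
u_k>\su,\qquad v_k>\sv\qquad\text{on }\partial B_{R_k}
\end{equation}
for large $k$. Define
\[
N_k=\sup_{B_{L+1}}\big(|u_k-\su|+|v_k-\sv|\big),\qquad \su_\lambda=\lambda^\alpha\su(\lambda\,\cdot),\qquad\sv_\lambda=\lambda^\beta\sv(\lambda\,\cdot).
\]
Then $N_k\to0$.

\medskip
\noindent\textbf{Claim:} There is $C_0>0$ such that, for large $k$ and $\lambda_k=1+C_0N_k$,
\begin{equation}\label{slide}
u_k\geq\su_{\lambda_k},\qquad v_k\geq\sv_{\lambda_k}\qquad\text{in }D_k=\{L\leq|y|\leq R_k\}.
\end{equation}

By \eqref{Z}, for $|y|\geq L$ and $\lambda\geq1$ the functions $\su_\lambda,\sv_\lambda$ have negative $\lambda$-derivatives. They tend to zero uniformly in this region as $\lambda\to\infty$. We can thus choose $C_0$ so that $u_k>\su_\lambda$ and $v_k>\sv_\lambda$ on $\partial B_L$ for all $\lambda>\lambda_k$. By \eqref{outer} the same inequalities hold on $\partial B_{R_k}$.

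Consider the set of $\lambda>\lambda_k$ for which $u_k\geq\su_\lambda$ and $v_k\geq\sv_\lambda$ in $D_k$. It contains all large $\lambda$ and is relatively closed. For $\lambda$ in this set, both differences are superharmonic in $D_k$, also across the singular point. They are positive on $\partial D_k$, so they are bounded below by a positive constant. Hence the set is open, and it is all of $(\lambda_k,\infty)$. This proves the claim.

\medskip
We have $N_k>0$. Otherwise $u_k-\su$ would be a nonnegative superharmonic function in $D_k$ that vanishes at interior points, contrary to \eqref{outer}. The functions
\[
(u_k-\su_{\lambda_k})/N_k\qquad\text{and}\qquad(v_k-\sv_{\lambda_k})/N_k
\]
are nonnegative and superharmonic in $D_k$, and uniformly bounded in $B_{L+1}$. By the weak Harnack inequality they are bounded in $L^1_{\rm loc}(\R^n)$. Also
\[
(\su_{\lambda_k}-\su,\ \sv_{\lambda_k}-\sv)/N_k\to C_0(Z_1,Z_2)
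\]
locally uniformly. Hence $(\phi_k,\psi_k)=(u_k-\su,v_k-\sv)/N_k$ is bounded in $L^1_{\rm loc}(\R^n)$.

This pair solves a linear system whose coefficients converge locally uniformly to those of Lemma \ref{onesided}. By interior estimates, a subsequence converges in $C^1_{\rm loc}$ to a solution $(\phi,\psi)$ with $\sup_{B_{L+1}}(|\phi|+|\psi|)=1$. The normalization of $u_k$ gives $\phi(0)=0$ and $\nabla\phi(0)=0$. By \eqref{slide}, $\phi\geq C_0Z_1$ and $\psi\geq C_0Z_2$ outside $B_L$. This contradicts Lemma \ref{onesided}.
\end{proof}

From now on, a bar denotes the mean over $\Sp$.

\begin{corollary}\label{harnack}
Let $(u,v)$ be a positive solution of \eqref{S} in $\Omega$. There is $C$ such that, for all large $\tau$,
\begin{gather*}
C^{-1}\bar U(\tau)\leq U,\qquad U+|\nabla U|+V^p\leq C\bar U(\tau),\\
C^{-1}\bar V(\tau)\leq V,\qquad V+|\nabla V|+U^q\leq C\bar V(\tau)
\end{gather*}
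on $[\tau-1,\tau+1]\times\Sp$.
\end{corollary}

\begin{proof}
Some care is needed because one exponent may be less than one. Let $A_\rho=\{1/\rho<|x|<\rho\}$. After a dilation, Theorem \ref{upper} gives a solution in $A_5$ with $u,v\leq C$. Put $m=\inf_{A_3}u$ and $m'=\inf_{A_3}v$. The weak Harnack inequality and the positivity of the Green function of $A_5$ give
\[
\int_{A_4}(u+v^p)\leq Cm,\qquad\int_{A_4}(v+u^q)\leq Cm' .
\]
In particular $(m')^p\leq Cm$. Let $S(\rho)=\sup_{A_\rho}(u+v^p)$ and $\sigma=1-1/n$. For $\rho\leq4$, interpolation gives
\begin{gather*}
\|v^p\|_{L^n(A_\rho)}\leq CS(\rho)^\sigma m^{1-\sigma},\\
\|u^q\|_{L^n(A_\rho)}^p\leq CS(\rho)^{pq\sigma}(m')^{p(1-\sigma)}\leq CS(\rho)^\sigma m^{1-\sigma}.
\end{gather*}
The last step uses $S\leq C$ and $pq>1$. For $3\leq\rho<\rho'\leq4$, apply the interior estimate
\[
\sup_{A_\rho}w\leq C(\rho'-\rho)^{-n}\|w\|_{L^1(A_{\rho'})}+C\|\Delta w\|_{L^n(A_{\rho'})}
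\]
to $u$ and to $v$. By Young's inequality,
\[
S(\rho)\leq\tfrac12S(\rho')+C(\rho'-\rho)^{-n\max\{1,p\}}m .
\]
The standard iteration lemma yields $S(3)\leq Cm$. By symmetry, $\sup_{A_3}(v+u^q)\leq Cm'$. The gradient bounds follow from interior estimates.
\end{proof}

\subsection{The Pohozaev invariant and removability}

Let $\gamma=0$. Multiply the two equations in \eqref{cyl} by $\dot V$ and $\dot U$, add them, and integrate over $\Sp$. The first-order terms cancel, and we find that
\begin{equation}\label{P}
P(u,v)=\fint_{\{t\}\times\Sp}\Big(\dot U\dot V-\nabla_\theta U\cdot\nabla_\theta V-\alpha\beta UV+\frac{V^{p+1}}{p+1}+\frac{U^{q+1}}{q+1}\Big)
\end{equation}
does not depend on $t$. For a radial solution it equals $E$.

Two lemmas precede the proof of Theorem \ref{lower}. The first holds for all $\gamma\geq0$. Put
\[
\mu(t)=\max_{\{t\}\times\Sp}\max\{U^{1/\alpha},V^{1/\beta}\}.
\]

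\begin{lemma}\label{eps}
There is $\varepsilon_0=\varepsilon_0(n,p,q)>0$ such that the origin is removable whenever $\mu(t)\leq\varepsilon_0$ for all large $t$.
\end{lemma}

\begin{proof}
Let $\mu_j=\sup_{t\geq j}\mu(t)$. For $|x|\leq e^{-j}$ we have $-\Delta u\leq\mu_j^{\alpha+2}|x|^{-\alpha-2}$. Since $u=o(|x|^{2-n})$, the maximum principle gives
\[
u(x)\leq\mu_j^\alpha e^{\alpha j}+\frac{\mu_j^{\alpha+2}}{\alpha\ha}|x|^{-\alpha}\qquad\text{for }|x|\leq e^{-j}.
\]
The analogous bound holds for $v$. Hence $\mu_{j+1}\leq e^{-1}\mu_j(1+C\mu_j^2)$ when $\mu_j\leq1$. If $\varepsilon_0$ is small, $\mu_j$ decays geometrically, so $\prod(1+C\mu_j^2)$ converges. It follows that $\mu_j\leq Ce^{-j}$. Thus $u$ and $v$ are bounded, and the origin is removable.
\end{proof}

The second lemma gives the sign of the Pohozaev invariant at a neck.

\begin{lemma}\label{neck}
Let $\gamma=0$, and let $\tilde U,\tilde V$ be positive functions on $\R$ with
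\[
\mathcal L_1\tilde U=a_0\tilde V^p,\qquad\mathcal L_2\tilde V=b_0\tilde U^q,\qquad\tilde U\geq\tilde U(0)=\tilde V(0)=1,
\]
where $a_0,b_0\geq0$ are constants. Then $-\alpha\beta+\frac{a_0}{p+1}+\frac{b_0}{q+1}\leq-\frac2n\alpha\beta$.
\end{lemma}

\begin{proof}
The first equation at the minimum point $t=0$ gives $a_0\leq\alpha\beta$. Since $\mathcal L_2\tilde V\geq b_0$, the maximum principle on $[-T,T]$ gives
\[
\tilde V(t)\geq\frac{b_0}{\alpha\beta}\big(1-e^{-\beta(t+T)}-e^{\alpha(t-T)}\big).
\]
Taking $t=0$ and letting $T\to\infty$, we get $b_0\leq\alpha\beta$. Now use $\frac1{p+1}+\frac1{q+1}=1-\frac2n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $(u,v)$ be singular. By Corollary \ref{harnack}, if one of $\bar U,\bar V,\mu$ tends to zero along a sequence, then all three do. So it suffices, for \eqref{low}, to exclude $\liminf_{t\to\infty}\mu(t)=0$.

Suppose that this lower limit vanishes. By Lemma \ref{eps} there are intervals $[s_k,s_k']$, with $s_k\to\infty$, on which $\mu\leq\varepsilon_0$ and
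\[
\mu(s_k)=\mu(s_k')=\varepsilon_0,\qquad\min_{[s_k,s_k']}\mu\to0 .
\]
Let $t_k$ minimize $\bar U$ on $[s_k,s_k']$. Then $\bar U(t_k)\to0$. By Corollary \ref{harnack}, both $t_k-s_k$ and $s_k'-t_k$ tend to infinity.

Suppose that $\gamma>0$. A subsequence of the translates of $(U,V)$ by $s_k$ converges to a positive solution of \eqref{LS} with $\mu\leq\varepsilon_0$ for $t\geq0$. By Lemma \ref{eps} it extends to an entire solution, contrary to Theorem A(i).

Suppose that $\gamma=0$. Evaluating \eqref{P} at $t_k$ and letting $k\to\infty$ gives $P(u,v)=0$. By Corollary \ref{harnack}, the numbers
\[
a_k=\bar V(t_k)^p/\bar U(t_k),\qquad b_k=\bar U(t_k)^q/\bar V(t_k)
\]
are bounded, and $a_kb_k^p=\bar U(t_k)^{pq-1}\to0$. Along a subsequence they tend to limits $a_0,b_0$ with $a_0b_0=0$. We may also assume that $U(t_k+\cdot)/\bar U(t_k)$ and $V(t_k+\cdot)/\bar V(t_k)$ converge in $C^1_{\rm loc}$ to positive functions $\tilde U,\tilde V$. In Euclidean variables the limits solve
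\[
-\Delta\tilde u=a_0\tilde v^p,\qquad-\Delta\tilde v=b_0\tilde u^q\qquad\text{in }\R^n\setminus\{0\}.
\]
One of them is a positive harmonic function, hence radial. The other extends to a positive superharmonic function on $\R^n$ whose Laplacian is a radial measure. By the Riesz representation it is radial too. The choice of $t_k$ gives $\tilde U\geq\tilde U(0)=\tilde V(0)=1$. By Lemma \ref{neck},
\[
0=\lim_{k\to\infty}\frac{P(u,v)}{\bar U(t_k)\bar V(t_k)}=-\alpha\beta+\frac{a_0}{p+1}+\frac{b_0}{q+1}<0 .
\]
This contradiction proves \eqref{low}.

It remains to find the sign of $P$ when $\gamma=0$. If the origin is removable, letting $t\to\infty$ in \eqref{P} gives $P(u,v)=0$. If it is not, then by \eqref{up}, \eqref{low} and Theorem \ref{class}, a sequence of translates converges to a Fowler-type solution $(U_0,V_0)$ with energy $P(u,v)$. Apply Lemma \ref{neck} to $U_0/U_0(t_0)$ and $V_0/V_0(t_0)$, translated so that a minimum point $t_0$ of $U_0$ is at the origin. We obtain
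\[
P(u,v)\leq-\tfrac2n\alpha\beta\,U_0(t_0)V_0(t_0)<0 .\qedhere
\]
\end{proof}

\section{Convergence to a Fowler-type solution}\label{conv}

We now use Simon's rescaling argument, as in \cite{KMPS,CDS}. We apply it first to the angular derivatives and then to the spherical means.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorems \ref{upper} and \ref{lower}, $U$ and $V$ lie between two positive constants for large $t$. Their derivatives of every order are then bounded. By Theorem \ref{class}, every sequence of translates by times $t_k\to\infty$ has a subsequence that converges in $C^2_{\rm loc}$ to a Fowler-type solution.

Let $\bar X(t)$ be the phase vector formed from $\bar U$ and $\bar V$, and let $\Gamma$ be the set of its limit points as $t\to\infty$. This set is compact, connected and invariant under \eqref{ODE}. If $\gamma>0$, then $\Gamma=\{X_*\}$. If $\gamma=0$, then $E=P(u,v)$ on $\Gamma$. By Proposition \ref{rigid}, $\Gamma$ is then $\{X_*\}$ or a periodic orbit.

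\medskip
\noindent\textbf{Claim 1:} There is $\nu>0$ such that $U-\bar U$, $V-\bar V$ and their first derivatives are $O(e^{-\nu t})$.

Let $Y$ run over a basis of the Killing fields of $\Sp$. The pair $(YU,YV)$ solves the linearization of \eqref{cyl} at $(U,V)$, and it has zero spherical means. Put
\[
B(\tau)=\max_Y\ \sup_{[\tau,\infty)\times\Sp}\big(|YU|+|YV|\big).
\]
We show that for some $T$ we have $B(\tau+T)\leq\frac12B(\tau)$ for all $\tau\geq T$. Otherwise there are a field $Y$ and times $\tau_k,s_k$, with $\tau_k\to\infty$ and $s_k-\tau_k\to\infty$, such that $|YU|+|YV|>\frac12B(\tau_k)$ somewhere on $\{s_k\}\times\Sp$. Translate by $s_k$ and divide by $B(\tau_k)$. A subsequence converges to a bounded nontrivial Jacobi field of a Fowler-type solution, with zero spherical means. This contradicts Proposition \ref{jf}.

Thus $B$ decays exponentially. Interior estimates for the linearized system give the same decay for the derivatives of $YU$ and $YV$. The claim follows.

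\medskip
Averaging \eqref{cyl}, and using \eqref{P} when $\gamma=0$, we now have
\begin{align}
\dot{\bar X}&=\mathcal F(\bar X)+O(e^{-\nu t}),\label{avg}\\
E(\bar X)&=P(u,v)+O(e^{-\nu t})\qquad\text{if }\gamma=0 .\label{avgE}
\end{align}

\medskip
\noindent\textbf{Claim 2:} There is $\kappa\in(0,\nu)$ such that $\dist(\bar X(t),\Gamma)=O(e^{-\kappa t})$.

Put
\[
D(\tau)=\sup_{t\geq\tau}\dist(\bar X(t),\Gamma)+e^{-\nu\tau/3}.
\]
It suffices again to find $T$ with $D(\tau+T)\leq\frac12D(\tau)$ for all $\tau\geq T$. If there is none, there are $\tau_k\geq k$ with $D(\tau_k+k)>\frac12\delta_k$, where $\delta_k=D(\tau_k)\to0$. For large $k$ there is then $s_k\geq\tau_k+k$ with $\dist(\bar X(s_k),\Gamma)\geq\frac14\delta_k$. Note that $e^{-\nu t}\leq\delta_k^3$ for $t\geq\tau_k$.

Let $X^k$ be the solution in $\Gamma$ for which $X^k(0)$ is nearest to $\bar X(s_k)$. Along a subsequence, $X^k$ tends to a solution $X$ in $\Gamma$. By \eqref{avg} and Gronwall's inequality, we may also assume that
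\[
\delta_k^{-1}\big(\bar X(s_k+\cdot)-X^k\big)\to y
\]
locally uniformly. The limit solves the linearized system along $X$, and
\[
|y(0)|\geq\tfrac14,\qquad y(0)\perp\dot X(0),\qquad\dist\big(y(t),\R\dot X(t)\big)\leq1\quad\text{for all }t\in\R .
\]

Suppose that $\Gamma=\{X_*\}$. Then $y$ is a bounded nontrivial solution of $\dot y=Ay$. If $\gamma>0$, this contradicts hyperbolicity. If $\gamma=0$, then \eqref{avgE} gives
\[
\tfrac12D^2E(X_*)(y(0),y(0))=\lim_{k\to\infty}\delta_k^{-2}\big(E(\bar X(s_k))-E(X_*)\big)=0 ,
\]
contrary to Lemmas \ref{cone}(i) and \ref{eq}.

Suppose that $\Gamma$ is a periodic orbit, so that $\gamma=0$. Write $y=c(t)\dot X+w$ with $w\perp\dot X$ and $|w|\leq1$. Since $y$ and $\dot X$ solve the same linear system,
\[
\dot c\,|\dot X|^2=\langle D\mathcal F(X)w,\dot X\rangle+\langle w,\ddot X\rangle .
\]
The right-hand side is bounded, so $y$ grows at most linearly. By Lemma \ref{cone}, $W(\dot X,y)\neq0$. On the other hand, \eqref{dE} and \eqref{avgE} give
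\[
W(\dot X(0),y(0))=\lim_{k\to\infty}\delta_k^{-1}\big(E(\bar X(s_k))-E(X^k(0))\big)=0 .
\]
This contradiction proves Claim 2.

\medskip
If $\Gamma=\{X_*\}$, the theorem follows from the two claims. Otherwise we must still find the phase. Fix a solution $X$ in $\Gamma$. For large $t$, nearest point projection onto $\Gamma$ gives a $C^1$ function $\sigma$ with
\[
\bar X(t)=X(\sigma(t))+w(t),\qquad w(t)\perp\dot X(\sigma(t)),\qquad w(t)=O(e^{-\kappa t}).
\]
Differentiating the orthogonality relation and using \eqref{avg}, we get $\dot\sigma=1+O(e^{-\kappa t})$. Hence $\sigma(t)=t+\sigma_\infty+O(e^{-\kappa t})$ for some $\sigma_\infty\in\R$. Let $(U_0,V_0)$ be the Fowler-type solution with phase vector $X(\cdot+\sigma_\infty)$. By Claim 1,
\[
|U-U_0|+|V-V_0|=O(e^{-\kappa t}).
\]
Since $U_0$ and $V_0$ are bounded below by a positive constant and $e^{-t}=|x|$, the theorem is proved.
\end{proof}

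\end{document}
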